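\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\ssum}{{\textstyle\sum^*}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Entropy decay for the Coulomb plasma]{Entropy decay for the kinetic Fokker-Planck equation with Coulomb mean field interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ Langevin particles on the three-dimensional torus, with friction $\gamma$ and the unregularized repulsive Coulomb interaction in the mean field scaling. For $N$ large, the relative entropy of any exchangeable law with respect to the Gibbs measure is shown to decay exponentially at rate $c\min(\gamma,\gamma^{-1})$. There is no additive error, the coupling is arbitrary, and $c$ depends neither on $N$ nor on $\gamma$. The Hessian of the potential is not bounded from below. We replace such a bound by a monotonicity property of the Brenier map between exchangeable measures, under the exchange of two particles.
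\end{abstract}

\maketitle

\section{Introduction}

This paper deals with $N$ charges on the torus $\TT=\RR^3/\mathbb Z^3$, in contact with a heat bath:
\begin{equation}\label{sde}
\left\{
\begin{aligned}
\dd x^i_t&=v^i_t\,\dd t\\
\dd v^i_t&=\sqrt{2\gamma}\,\dd B^i_t-\gamma v^i_t\,\dd t-\frac1N\sum_{j\ne i}\nabla W(x^i_t-x^j_t)\,\dd t .
\end{aligned}
\right.
\end{equation}
The $B^i$ are independent Brownian motions and $\gamma>0$ is the friction. The interaction is the periodic Coulomb potential with coupling $\beta>0$,
\[
-\Delta W=4\pi\beta(\delta_0-1),\qquad \int_\TT W=0,
\]
so that $W(x)-\beta/|x|$ is smooth near the origin. The force is $-\nabla V$, where
\[
V(x)=\frac1N\sum_{i<j}W(x_i-x_j).
\]
The Gibbs measure is $\mu=m\otimes\mathfrak g$, with $m=Z^{-1}e^{-V}\dd x$ and $\mathfrak g$ the standard Gaussian measure on $\RR^{3N}$. If the law $P_t$ of the system has density $h_t$ with respect to $\mu$, then
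\begin{equation}\label{kfp}
\partial_th+v\cdot\nabla_xh-\nabla V\cdot\nabla_vh=\gamma(\Delta_vh-v\cdot\nabla_vh).
\end{equation}

The question is whether \eqref{kfp} relaxes at a speed independent of $N$. For interactions with bounded Hessian, Guillin, Liu, Wu and Zhang \cite{GLWZ} gave a positive answer in $H^1(\mu)$, using Villani's hypocoercivity \cite{Villani} and uniform functional inequalities. They proposed entropic convergence as the next problem, because the entropy, unlike the $H^1$ norm, grows only linearly in $N$ on product data. Uniform entropy decay is known for regular interactions \cite{M17,GM,CLRW}.

For singular potentials, exponential ergodicity was obtained in \cite{HM,LM,BGH,CHSG}, with rates that depend on $N$. For the Coulomb Gibbs measure itself, Becker and Menegaki \cite{BM} proved a uniform Poincar\'e inequality at weak coupling. Guillin, Liu, Nectoux and Wu \cite{GLNW} proved a uniform logarithmic Sobolev inequality on $\TT$ for small charge, and Rosenzweig \cite{Ros} treated the planar gas at all temperatures. These inequalities govern the overdamped dynamics. The passage to \eqref{kfp} usually needs a bound on $\nabla^2V$. Lu \cite{Lu} removed the upper bound by means of an optimal transport corrector, for convex potentials; see \cite{LL1,LL2} for further developments. The Hessian of the Coulomb potential, however, has two eigenvalues of order $-|x|^{-3}$.

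We prove that, for every $\beta$, all large $N$, every $\gamma>0$ and every exchangeable $P_0$,
\[
H(P_t|\mu)\le2\exp\Big(-\frac{c(\beta)\,t}{\gamma+\gamma^{-1}}\Big)H(P_0|\mu).
\]
To our knowledge no such estimate was available for the Coulomb force. No logarithmic Sobolev inequality for $m$ is assumed or used.

A second motivation comes from the Vlasov-Poisson-Fokker-Planck equation. At fixed friction it has been derived from \eqref{sde} in \cite{BJS} (dimension two) and \cite{FW} (dimension three), and uniform in time propagation of chaos is the subject of \cite{UiT}. Our argument does not go through this equation. It therefore also applies when $\gamma$ vanishes arbitrarily fast with $N$. In that regime \eqref{sde} is close to the Hamiltonian Coulomb dynamics, whose mean field limit is an open problem which we do not solve.

Section 2 states the results. Section 3 gives the version of Lu's estimate that we need. Section 4 contains the main new ingredient, an approximate displacement convexity of the Coulomb free energy. Theorem \ref{thm1} is proved in Section 5 and Theorem \ref{thm2} in Section 6. Section 7 discusses the rate and the limits of the method.

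\section{Main results}

\subsection{Framework}
The energy $|v|^2/2+V$ is bounded from below and tends to infinity at collisions, and the generator applied to it is at most $3N\gamma$. Hence \eqref{sde} has a unique global solution from any state with distinct positions, and no collision occurs.

A function, set or law is called \emph{symmetric} (or exchangeable) if it is invariant under permutations of the particles. The dynamics preserves this property. We write $H(P|Q)=\int\log\frac{\dd P}{\dd Q}\,\dd P$, and identify measures on $\TT^N$ with their Lebesgue densities. We often use the entropy inequality
\begin{equation}\label{DV}
\int f\,\dd P\le H(P|Q)+\log\int e^f\dd Q .
\end{equation}
Set $\tau_\gamma=\gamma+\gamma^{-1}$. Unless stated otherwise, $C$ denotes a constant depending only on $\beta$, and subscripts indicate further dependence.

\subsection{Lu's corrector}
Let $T$ be the Brenier map from the position marginal $\rho_t$ to a fixed target $\nu$, and let $u=x-T(x)$. The idea of \cite{Lu} is to differentiate $\EE[u\cdot v]$ in time. Up to the velocity Fisher information, this controls
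\[
\cJ=\EE\big[\log\det\nabla T+\nabla V\cdot u\big].
\]
For convex $V$ and $\nu=m$ one has $\cJ\ge H(\rho_t|m)$, which closes the estimate.

We replace convexity by the following observation. If $\rho_t$ and $\nu$ are symmetric, monotonicity of $T$ at a configuration and at its image under the exchange of $i$ and $j$ gives
\[
(T_i(x)-T_j(x))\cdot(x_i-x_j)\ge0 .
\]
For a repulsive radial potential this bounds $\nabla V\cdot u$ from below by the \emph{energy} instead of the force. It is a weak substitute for the preservation of the order of the particles, which yields displacement convexity in dimension one (see for instance \cite{EHL}). A Hardy inequality and a refinement of Lu's estimate then show that the short range loss is a small fraction of the entropy.

\subsection{Main results}
The first theorem concerns bounded densities, and carries most of the work.

\begin{thm}\label{thm1}
Let $\beta,\theta>0$. There exist $\Theta$ and $N_0$, depending only on $\beta$ and $\theta$, with the following property. If $N\ge N_0$, $\gamma>0$, $M\ge0$, and $P_0\le e^M\mu$ is a symmetric probability measure, then
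\[
H(P_t|\mu)\le\theta(M+1)\qquad\text{for all }t\ge\Theta\tau_\gamma .
\]
\end{thm}

The second one removes both the boundedness and the additive term.

\begin{thm}\label{thm2}
Let $\beta>0$. There exist $c>0$ and $N_0$, depending only on $\beta$, such that for all $N\ge N_0$, all $\gamma>0$, all symmetric $P_0$ and all $t\ge0$,
\[
H(P_t|\mu)\le2e^{-ct/\tau_\gamma}H(P_0|\mu).
\]
If moreover $h_0\in L^2(\mu)$, then $\|h_t-1\|_{L^2(\mu)}\le2e^{-ct/\tau_\gamma}\|h_0-1\|_{L^2(\mu)}$.
\end{thm}

Let $\cM=(2\pi)^{-3/2}e^{-|v|^2/2}\dd x\,\dd v$ be the Maxwellian on $\TT\times\RR^3$, and let $P_t^{k}$ be the law of $k$ particles.

\begin{cor}\label{cor}
In the setting of Theorem \ref{thm2}, for $1\le k\le N$,
\[
H(P_t^k|\cM^{\otimes k})\le\frac kN\Big(4e^{-ct/\tau_\gamma}H(P_0|\mu)+C\Big).
\]
\end{cor}

\subsection{Examples}
Let $P_0=f_0^{\otimes N}$, where $H(f_0|\cM)<\infty$ and $f_0$ has finite Coulomb energy. Then $H(P_0|\mu)\le C_{f_0}N$, since $Z$ is bounded by Lemma \ref{lemZ}. So the whole system is close to $\mu$ in total variation after a time of order $\tau_\gamma\log N$. Any fixed number of particles is close to equilibrium after a time of order $\tau_\gamma$. Both statements hold for every sequence $\gamma=\gamma_N$.

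Now fix $\gamma$, and suppose that $P^k_t\to f_t^{\otimes k}$ in total variation as $N\to\infty$, locally uniformly in $t$. By Corollary \ref{cor}, $f_t$ converges exponentially fast to $\cM$ and the convergence of $P_t^k$ is uniform on $[0,\infty)$.

\section{The Wasserstein corrector}

In this section $V$ is replaced by an arbitrary smooth potential on $\TT^N$, and $m,\mu$ are modified accordingly. We call $h_0$ \emph{regular} if it is smooth, bounded together with its derivatives, and bounded from below by a positive constant. Then $h_t$ is regular, $\sup h_t\le\sup h_0$, and $\rho_t$ is smooth and positive. With $I=\int|\nabla_vh|^2h^{-1}\dd\mu$ we have
\begin{equation}\label{diss}
\frac{\dd}{\dd t}H(P_t|\mu)=-\gamma I,\qquad H(P_t|\mu)-H(\rho_t|m)\le\frac I2 .
\end{equation}
The second bound is the Gaussian logarithmic Sobolev inequality.

Let $\bar v(x)$ and $\Sigma(x)$ be the conditional mean and covariance of $v$ given $x$. The Cram\'er-Rao inequality and \eqref{DV} give
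\begin{equation}\label{CR}
\EE\big[|\bar v|^2+\tr(\Sigma+\Sigma^{-1}-2\,\mathrm{Id})\big]\le I,\qquad \EE|\bar v|^2\le2H(P_t|\mu).
\end{equation}

Let $\nu$ be a smooth positive density on $\TT^N$. By \cite{Cor}, the optimal map from $\rho_t$ to $\nu$ lifts to a smooth diffeomorphism $T=\nabla\varphi$ of $\RR^{3N}$, with $\varphi$ convex and $\varphi-|x|^2/2$ periodic. It depends smoothly on $t$, by the implicit function theorem applied to the Monge-Amp\`ere equation $\rho_t=\nu(T)\det\nabla T$. Every real coordinate of $u=x-T(x)$ lies in $[-\frac12,\frac12]$. Put
\[
S=T^{-1},\qquad\chi_a(s)=(s^{-1/2}-a)_+,\qquad\cX_a=\int\tr\chi_a(\nabla S)\,\dd\nu,\qquad\cC=\EE[u\cdot v].
\]
The function $\chi_a$ is convex and nonincreasing. If $\lambda_k$ are the eigenvalues of $\nabla T$, then $\cX_a=\EE\sum_k(\sqrt{\lambda_k}-a)_+$.

For $K=0$ the next statement is essentially Lu's estimate \cite{Lu}. The additional term $\cX_a$ will pay for the pairs of particles which $S$ brings very close to each other.

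\begin{prop}\label{propdyn}
Let $K\ge0$ and $a_K=4(K+2)$. Then
\[
\cC'+\gamma\cC+\cJ+K\cX_{a_K}\le2(K+2)^2I .
\]
\end{prop}

\begin{proof}
Put $\zeta=\partial_tT+\nabla T\,\bar v$. Differentiation gives
\[
\cC'+\gamma\cC=\EE\big[|\bar v|^2-\bar v\cdot\zeta+\tr((\mathrm{Id}-\nabla T)\Sigma)-\nabla V\cdot u\big].
\]
The image of $\rho_t$ under $T$ does not depend on $t$, so $\EE[\nabla g(T)\cdot\zeta]=0$ for every smooth periodic $g$. The choice $g=\partial_t\varphi\circ S$ gives $\EE[\partial_tT\cdot(\nabla T)^{-1}\zeta]=0$. Since $\bar v=(\nabla T)^{-1}(\zeta-\partial_tT)$, we get
\[
\EE[\bar v\cdot\zeta]=\EE[\zeta\cdot(\nabla T)^{-1}\zeta]\ge0 .
\]

Let $\sigma_k$ be the diagonal entries of $\Sigma$ in an eigenbasis of $\nabla T$. Then $\tr\Sigma^{-1}\ge\sum_k\sigma_k^{-1}$. By \eqref{CR}, it suffices to prove that for all $\sigma,\lambda>0$,
\[
\sigma(1-\lambda)+\log\lambda+K(\sqrt\lambda-a_K)_+\le2(K+2)^2(\sigma+\sigma^{-1}-2).
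\]
If $\sqrt\lambda\le a_K$, the left side is at most $\sigma-1-\log\sigma\le\sigma+\sigma^{-1}-2$. Otherwise it is at most $-\sigma\lambda/2+(K+2)\sqrt\lambda$. This is nonpositive when $\sigma\ge1/2$. When $\sigma<1/2$ it is at most $(K+2)^2/(2\sigma)$, while $\sigma+\sigma^{-1}-2\ge1/(4\sigma)$.
\end{proof}

\section{The Coulomb interaction}

\subsection{Splitting of the potential}
Let $\eta=\tilde\eta*\tilde\eta$, where $\tilde\eta$ is a smooth radial probability density supported in $B_{1/2}$. For $0<r\le1/10$ put $W_r=W*r^{-3}\eta(\cdot/r)$, and define $V_r,Z_r,m_r$ from $W_r$ as before. The index $r=0$ refers to $W$ itself. The function $W_r$ is smooth, has mean zero and has nonnegative Fourier coefficients. By Newton's theorem,
\[
W-W_r=\beta\Big(\sum_{n\in\mathbb Z^3}w_r(\cdot+n)-\int w_r\Big),\qquad
w_r(x)=\int_{|x|}^\infty\Big(1-\int_{B_{t/r}}\eta\Big)\frac{\dd t}{t^2}.
\]
Thus $w_r$ is radially nonincreasing, is nondecreasing in $r$, and satisfies
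\begin{equation}\label{w}
0\le w_r\le|x||\nabla w_r|\le\frac{\one_{|x|\le r}}{|x|},\qquad|\nabla^2w_r|\le\frac C{|x|^3},\qquad w_r\ge\frac1{|x|}-\frac Cr .
\end{equation}

Let $\pi_x=\frac1N\sum_i\delta_{x_i}$ and $\kappa(x)=\|\nabla^2W_r*\pi_x\|_\infty\le C_r$. Since $V_r(x)=\frac N2\langle\pi_x,W_r*\pi_x\rangle-\frac12W_r(0)$, positive definiteness and Taylor's formula give
\begin{equation}\label{long}
V_r(y)-V_r(x)-\nabla V_r(x)\cdot(y-x)\ge-\tfrac12\kappa(x)|y-x|^2 .
\end{equation}
They also give $V_r\ge-C/r$. As $Z_r\ge1$ by Jensen's inequality, $m_r\le C_r$.

Uniform bounds on partition functions are due to Duerinckx and Jabin at high temperature and to Wang and Zhao at all temperatures; see \cite{WZ} and the discussion in \cite{GLNW}. We include a short proof of the form we need.

\begin{lem}\label{lemZ}
We have $Z_r+\int m_r^2\le C$ for $0\le r\le1/10$, and $\int e^{\beta/(N|x_1-x_2|)}\dd m\le C$. There is $r_0=r_0(\beta)$ such that for $r\le r_0$,
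\[
\int\frac{m^2}{m_r}\le C,\qquad H(m_r|m)\le C\sqrt r .
\]
\end{lem}

\begin{proof}
Let $k\ge-1$ be even, with $\int k=0$ and $\|k\|_2^2\le1/60$. Put $V_{[k]}=\frac1N\sum_{i<j}k(x_i-x_j)$. We claim that
\begin{equation}\label{Zk}
\int e^{-V_{[k]}}\le1+120\|k\|_2^2 .
\end{equation}
Under Lebesgue measure, $D_i=\frac1N\sum_{j<i}k(x_i-x_j)\ge-1$ are martingale differences. Their conditional variances are $Q_i=\|\frac1N\sum_{j<i}k(\cdot-x_j)\|_2^2$. Since $e^{-2t}\le1-2t+15t^2$ for $t\ge-1$, we have $\int e^{-2V_{[k]}-15\sum Q_i}\le1$. By the Cauchy-Schwarz and Jensen inequalities,
\[
\Big(\int e^{-V_{[k]}}\Big)^2\le\int e^{15\sum Q_i}\le\max_i\int e^{15NQ_i}.
\]
Hoeffding's inequality in Hilbert space \cite[Theorem 3.5]{Pin} bounds the measure of $\{NQ_i>t\}$ by $2e^{-t/(2\|k\|_2^2)}$. This gives \eqref{Zk}.

For $0\le r<r'$, the kernel $W_r-W_{r'}$ is at least $-Cr'^2$ and has $L^2$ norm at most $C\sqrt{r'}$. Choose $r_0$ so that \eqref{Zk} applies to this kernel and its multiples by $2$ and $4$ whenever $r'\le r_0$. Since $V_r\ge-C/r_0$ for $r\ge r_0$, we obtain $\int e^{-2V_r}\le C$ for all $r$. This proves the first bound.

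Let $r\le r_0$ and $k=W-W_r$. Then $\int m^2/m_r\le Z_r\int e^{-V_r-2V_{[k]}}\le C$ by Cauchy-Schwarz. Next,
\[
H(m_r|m)=\int V_{[k]}\dd m_r+\log\int e^{-V_{[k]}}\dd m_r\le\|m_r\|_2\big(\|V_{[k]}\|_2+\|e^{-V_{[k]}}-1\|_2\big).
\]
Here $\|V_{[k]}\|_2\le\|k\|_2$ and $\|e^{-V_{[k]}}-1\|_2^2\le\int e^{-2V_{[k]}}-1\le C\|k\|_2^2$.

Finally, let $V'$ be the part of $V$ which involves neither $x_1$ nor $x_2$. Then $V\ge V'+\beta/(N|x_1-x_2|)-C$, because $W$ is bounded from below. Also $Z\ge\int e^{-V'}$ by Jensen's inequality. The exponential bound follows.
\end{proof}

\subsection{Admissible densities}
We shall run the dynamics with the smooth potential $V_\eps$, and then let $\eps\to0$. A probability density $\rho$ on $\TT^N$ is \emph{admissible} if it is smooth, positive and symmetric, and $\rho\le e^Mm_\eps$.

For fixed $N$ and $M$ these densities are bounded uniformly in $\eps$. Moreover $m_\eps\to m$ boundedly almost everywhere, and $V_\eps\to V$ in $W^{1,1}$. So replacing $V_\eps,m_\eps$ by $V,m$ in $\cJ$, in $H(\rho|\cdot)$, or in the bound $\int f\rho\le e^M\int f\,\dd m_\eps$ for a fixed integrable $f\ge0$, makes an error which vanishes as $\eps\to0$, uniformly in $\rho$. \emph{We always take $\eps$ small in terms of all other parameters, including $N$ and $M$, and absorb these errors.} The symbol $o(1)$ refers to $N\to\infty$, uniformly in $M$ and $\rho$.

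From now on $r\le r_0$, the target is $\nu=m_r$, and $\rho$ is admissible. We let $y$ have law $\nu$, and put $x=S(y)$ and $u=x-y$.

By \eqref{DV} and Lemma \ref{lemZ}, the quantities $\int\rho\log\rho$ and $H(\rho|\nu)$ are at most $2M+C$, and $\int\nu\log\nu\le C$. Lebesgue measure on $\TT^N$ satisfies Talagrand's inequality with a constant independent of $N$ \cite{OV}. Therefore
\begin{equation}\label{apriori}
H(\rho|\nu)+\EE|u|^2\le C(M+1),\qquad\text{and also}\quad|u|^2\le N .
\end{equation}
Under Lebesgue measure, Hoeffding's inequality on a finite net shows that $\{\kappa>t\}$ is exponentially unlikely. By Lemma \ref{lemZ} and Cauchy-Schwarz,
\begin{equation}\label{LD}
m(\kappa>t)+\nu(\kappa>t)\le C_{r,t}\,e^{-c_{r,t}N},\qquad t>0 .
\end{equation}
Let $Y=\max_{i<j}\beta/(N|x_i-x_j|)$. Lemma \ref{lemZ} gives $m(Y>t)\le CN^2e^{-t}$. Hence, for every event $A$,
\begin{equation}\label{Y}
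\EE[Y\one_A]\le(M+10\log N)\,\mathbb P(A)+CN^{-8}.
\end{equation}

Put $\psi(s)=s-1-\log s$. The entropy controls the derivative of $S$.

\begin{lem}\label{lempsi}
For $N$ large in terms of $r$, $\ \EE\tr\psi(\nabla S(y))\le C(M+1)$.
\end{lem}

\begin{proof}
Integration by parts gives $\EE\tr(\nabla S-\mathrm{Id})=\EE[\nabla V_r(y)\cdot u]$. The Monge-Amp\`ere equation gives $-\EE\log\det\nabla S=\int\rho\log\rho-\int\nu\log\nu$. So by \eqref{long},
\[
\begin{aligned}
\EE\tr\psi(\nabla S)&=H(\rho|\nu)-\EE\big[V_r(x)-V_r(y)-\nabla V_r(y)\cdot u\big]\\
&\le H(\rho|\nu)+\tfrac12\EE[\kappa(y)|u|^2].
\end{aligned}
\]
Conclude with \eqref{apriori} and \eqref{LD} for $t=1$.
\end{proof}

\subsection{Pairs of particles}
For $i<j$ and each lift $z\in\RR^3$ of $y_i-y_j$, put $X=z+u_i-u_j$. This is a lift of $x_i-x_j$, and $|X-z|\le\sqrt3$. We write $\sum^*$ for $\frac1N$ times the sum over all pairs $i<j$ and all lifts $z$.

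\begin{lem}\label{lempairs}
We always have $X\cdot z\ge0$. Fix $\Lambda\ge2$, $a\ge1$ and $L=2a\sqrt{2\Lambda}$. Then
\begin{equation}\label{collapse}
\EE\ssum\frac1{|X|}\one_{\{|X|\le r,\ L|X|<|z|,\ X\cdot z\le\Lambda|X|^2\}}\le C\sqrt\Lambda\,\cX_a+o(1)(M+1).
\end{equation}
If $Lr\le1$, then also
\begin{equation}\label{hardy}
\EE\ssum\frac1{|X|}\min\Big(1,\frac{|X-z|^2}{|X|^2}\Big)\one_{\{|X|\le r,\ L|X|\ge|z|\}}\le(CL^5r^2+o(1))(M+1).
\end{equation}
\end{lem}

\begin{proof}
Step 1: fibers. Fix $i<j$, the other coordinates, and a center $c\in\TT$. For $z\in\RR^3$ let $y(z)$ be the configuration with $y_i=c+z/2$ and $y_j=c-z/2$. Integrating over $(y_i,y_j)$ and summing over lifts is the same as integrating over $(c,z)\in\TT\times\RR^3$.

Write $S=\nabla\varphi^*$. By uniqueness of the optimal map, the convex function $\varphi^*$ is symmetric. So $f(z)=2\varphi^*(y(z))$ is convex and even, and
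\[
\nabla f=X,\qquad\nabla^2f=A:=E_{ij}^{\top}\,\nabla S\,E_{ij},
\]
where $E_{ij}=2^{-1/2}(e_i-e_j)\otimes\mathrm{Id}_3$ is an isometry from $\RR^3$ into $\RR^{3N}$. In particular $X$ is odd in $z$ and $X\cdot z\ge0$.

Step 2: estimates on one fiber. Put $r_*=N^{-4/5}$ and, for $0<R\le4$,
\[
\omega_R(z)=\Big(\frac1{\max(|z|,r_*)}-\frac1R\Big)_+ .
\]
Let $F_1$ and $F_2$ be the summands in \eqref{collapse} and \eqref{hardy}. We claim that
\begin{align}
\int_{|z|>r_*}F_1\,\dd z&\le C\sqrt\Lambda\int\omega_4\tr\chi_a(A)\,\dd z,\label{f1}\\
\int_{|z|>r_*}F_2\,\dd z&\le CL^3\int\omega_{4Lr}\tr\psi(A)\,\dd z.\label{f2}
\end{align}

Suppose $F_1(z)\ne0$. Then $|z|\le2$. With $e=z/|z|$,
\[
2\int_{1/2}^1e\cdot A(tz)e\,\dd t\le\frac{2X\cdot z}{|z|^2}\le\frac{2\Lambda|X|^2}{|z|^2}.
\]
Since $\chi_a$ is nonnegative, convex and nonincreasing, Jensen's inequality gives
\[
2\int_{1/2}^1\tr\chi_a(A(tz))\,\dd t\ge\frac{|z|}{\sqrt{2\Lambda}\,|X|}-a\ge\frac{|z|}{2\sqrt{2\Lambda}\,|X|}.
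\]
Divide by $|z|$, integrate, and use $tz$ as the new variable. This is \eqref{f1}.

For \eqref{f2}, let $\Gamma(t)=\sqrt{1+t^2}-1$. This function is convex and comparable to $\min(t,t^2)$. The field $X-z$ is odd, so it has mean zero on each ball $B_b$ centered at $0$. Therefore
\[
|X(z)-z|\le C\int_{B_b}\frac{|A(z')-\mathrm{Id}|}{|z-z'|^2}\,\dd z',\qquad z\in B_b .
\]
The kernel has mass of order $b$. By Jensen's inequality and $\Gamma(|s-1|)\le C\psi(s)$,
\[
\int_{B_b}\Gamma\Big(\frac{|X-z|}b\Big)\dd z\le C\int_{B_b}\tr\psi(A)\,\dd z .
\]
On the shell $b/2<|z|\le b$ we have $F_2\le CL^3b^{-1}\Gamma(|X-z|/b)$. Also $F_2=0$ for $|z|>Lr$. Summing over $b=2^kr_*\le2Lr$, $k\ge1$, gives \eqref{f2}.

Step 3: exceptional terms. Take $R=4$ for \eqref{collapse} and $R=4Lr$ for \eqref{hardy}, and periodize $\omega_R$. For $l=3,4$ let
\[
\Omega_l=\big\{y:\ \|W_r*\pi_y\|_\infty\le l,\ \ \|\omega_R*\pi_y\|_\infty\le lR^2\big\}.
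\]
We have $\int\omega_R\le\frac{2\pi}3R^2$ and $\omega_R\le CN^{4/5}$, and $\omega_R$ is $CN^{8/5}$-Lipschitz. Bernstein's inequality on a net of polynomial size, together with $\nu\le C_r$, gives $\nu(\Omega_3^c)\le\exp(-c_{r,R}N^{1/5})$ for large $N$.

For each pair, at most one lift has $|X|\le r$, and its contribution to $\sum^*$ is at most $Y/\beta$. By \eqref{Y}, the terms with $y\notin\Omega_3$ or $|z|\le r_*$ contribute at most
\[
CN^2\Big[(M+\log N)\big(\nu(\Omega_3^c)+C_rr_*^3\big)+N^{-8}\Big]=o(1)(M+1).
\]

Step 4: summation. Along a fiber only two particles move. So for large $N$, a fiber which meets $\Omega_3$ is contained in $\Omega_4$. On such a fiber $V_r$ oscillates by at most an absolute constant, and the density $\nu$ varies by at most an absolute factor. We may thus multiply \eqref{f1} and \eqref{f2} by $\nu$ and integrate over these fibers. It remains to bound
\[
\EE\Big[\one_{\Omega_4}\frac1N\sum_{i<j}\omega_R(y_i-y_j)\tr g(E_{ij}^\top\nabla S\,E_{ij})\Big],\qquad g=\chi_a\ \text{ or }\ g=\psi .
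\]
By convexity of $g$, $\tr g(E_{ij}^\top\nabla S\,E_{ij})\le\tr(g(\nabla S)E_{ij}E_{ij}^\top)$. On $\Omega_4$ and for $\xi\in\RR^{3N}$,
\[
\frac1N\sum_{i<j}\omega_R(y_i-y_j)\frac{|\xi_i-\xi_j|^2}2\le\sum_i\omega_R*\pi_y(y_i)\,|\xi_i|^2\le4R^2|\xi|^2 .
\]
Since $g\ge0$, the expectation is at most $4R^2\,\EE\tr g(\nabla S)$. This proves \eqref{collapse}, and \eqref{hardy} follows from Lemma \ref{lempsi}.
\end{proof}

We can now state the substitute for displacement convexity. Put
\[
\cD=\beta\,\EE\ssum\Big(\frac{X\cdot z}{|X|^2}-2\Big)_+w_r(X)\ge0 .
\]

\begin{prop}\label{propstat}
There is $C_1=C_1(\beta)\ge1$ such that, for fixed $a\ge1$ and $r\le\min(r_0,1/(4a))$, every admissible $\rho$ satisfies
\[
\cJ\ge H(\rho|m)+\cD-\tfrac12\EE[\kappa(x)|u|^2]-C_1\cX_a-\big(Ca^5r^2+C\sqrt r+o(1)\big)(M+1).
\]
\end{prop}

\begin{proof}
The Monge-Amp\`ere equation gives
\[
\cJ=H(\rho|m)-H(\nu|m)+\EE\big[V(y)-V(x)-\nabla V(x)\cdot(y-x)\big].
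\]
We have $H(\nu|m)\le C\sqrt r$ by Lemma \ref{lemZ}. The contribution of $V_r$ to the bracket is bounded by \eqref{long}. The contribution of $V-V_r$ is $\beta\sum^*b$, where
\[
b=w_r(z)-w_r(X)-\nabla w_r(X)\cdot(z-X).
\]
Let $q=X\cdot z/|X|^2$, which is nonnegative by Lemma \ref{lempairs}. Then
\[
b=w_r(z)-w_r(X)+(q-1)|X||\nabla w_r(X)| .
\]
We now use \eqref{w}. If $|X|>r$ or $q\ge2$, then $b\ge(q-2)_+w_r(X)$. In the remaining case $b\ge-2/|X|$, because $q\ge0$. If also $|z-X|\le|X|/2$, Taylor's formula gives $b\ge-C|z-X|^2/|X|^3$. In all cases,
\[
b\ge(q-2)_+w_r(X)-\frac C{|X|}\min\Big(1,\frac{|X-z|^2}{|X|^2}\Big)\one_{\{|X|\le r,\ q\le2\}} .
\]
Apply Lemma \ref{lempairs} with $\Lambda=2$, so that $L=4a$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We first consider the dynamics with potential $V_\eps$, started from a regular symmetric density $h_0\le e^M$ with respect to $\mu_\eps=m_\eps\otimes\mathfrak g$. Then $\rho_t$ is admissible for all $t$. Let $\Theta\ge1$ and $t_*=\Theta\tau_\gamma$, and write $\langle\cdot\rangle$ for the time average over $[0,t_*]$.

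By \eqref{diss}, $\langle I\rangle\le M/(\gamma t_*)\le M/\Theta$. By \eqref{CR} and \eqref{apriori}, $|\cC|^2\le C(M+1)\min(I,2M)$. Hence
\[
|\langle\cC'\rangle|+\gamma\langle|\cC|\rangle\le C(M+1)\big(t_*^{-1}+\sqrt{\gamma/t_*}\big)\le C(M+1)\Theta^{-1/2}.
\]
So Proposition \ref{propdyn} gives, for every $K\ge0$ and uniformly in $\gamma$,
\begin{equation}\label{avg}
\langle\cJ+K\cX_{a_K}\rangle\le C_K(M+1)\Theta^{-1/2}.
\end{equation}

Fix $\theta\in(0,1)$ and $a=a_{2C_1}$. Then fix $r$ so small that Proposition \ref{propstat} applies and its last term is at most $\theta(M+1)$ for large $N$. Combining it with \eqref{avg} for $K=2C_1$, we get for large $\Theta$ and $N$
\begin{equation}\label{main}
\big\langle H(\rho_t|m)+\cD+C_1\cX_a\big\rangle\le\tfrac12\big\langle\EE[\kappa(x)|u|^2]\big\rangle+2\theta(M+1).
\end{equation}

The term with $\kappa$ will be easy to handle when $M/N$ is very small or very large. For the intermediate range we need two lemmas. The first one classifies macroscopic equilibria of finite energy, by multipliers of Morawetz type.

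\begin{lem}\label{lemrigid}
Let $\varrho$ be a probability measure on $\TT$ with $\iint|x-y|^{-1}\dd\varrho\,\dd\varrho<\infty$. Suppose that, for all smooth vector fields $\Phi$,
\begin{equation}\label{static}
D_\Phi(\varrho):=\int\dv\Phi\,\dd\varrho-\frac12\iint\nabla W(x-y)\cdot(\Phi(x)-\Phi(y))\,\dd\varrho\,\dd\varrho=0 .
\end{equation}
Then $\varrho$ is Lebesgue measure.
\end{lem}

\begin{proof}
Take any point of $\TT$ as origin. Let $1\le p<3$, $0<\delta<1$ and $[x]=(\delta^2+|x|^2)^{1/2}$. Let $\Phi=\vartheta(|x|)x/|x|$, where $\vartheta(t)=t[t]^{-p}$ is multiplied by a fixed cutoff equal to $1$ on $[0,\frac14]$ and to $0$ beyond $\frac13$. Then
\[
\dv\Phi\ge(3-p)[x]^{-p}-C,\qquad\vartheta'\ge-(p-1)[t]^{-p}-C .
\]
Since $\vartheta\ge0$, for $|x-y|\le1/10$ we have
\[
\begin{aligned}
(\Phi(x)-\Phi(y))\cdot(x-y)&\ge(\vartheta(|x|)-\vartheta(|y|))(|x|-|y|)\\
&\ge-\big((p-1)([x]^{-p}+[y]^{-p})+C\big)|x-y|^2 .
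\end{aligned}
\]

For $s\le1/10$ put $J_p=\int[x]^{-p}\dd\varrho$ and $U_s=\sup_x\int_{|x-y|\le s}|x-y|^{-1}\dd\varrho(y)$. Split $W$ at the scale $s$. By \eqref{w}, the short range part contributes at most $\beta(p-1)U_sJ_p+C_\varrho$ to the second term of \eqref{static}; the first summand is absent when $p=1$. The smooth part contributes at most $C_s\int[x]^{1-p}\dd\varrho\le\frac{3-p}2J_p+C_{s,p}$. Thus
\[
\Big(\frac{3-p}2-\beta(p-1)U_s\Big)J_p\le C_{\varrho,s,p},
\]
uniformly in $\delta$ and in the origin.

We use this three times, letting $\delta\to0$. With $p=1$ it shows that $U_{1/10}<\infty$. It then applies with some $p>1$ close to $1$, and shows that $U_s\to0$ as $s\to0$. It therefore applies with $p=5/2$ and $s$ small.

Consequently $\sup_x\int|x-y|^{-5/2}\dd\varrho(y)<\infty$, and $W*\varrho$ is of class $C^1$. Now \eqref{static} reads $\nabla\varrho=-\varrho\nabla(W*\varrho)$, so $\varrho$ is proportional to $e^{-W*\varrho}$. Then
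\[
\int(\varrho-1)\log\varrho=-\int(\varrho-1)\,W*(\varrho-1)\le0,
\]
which forces $\varrho=1$.
\end{proof}

\begin{lem}\label{lemmacro}
Let $R,\kappa_1>0$. If $\Theta$ and $N$ are large enough in terms of $\beta,r,R,\kappa_1$, then $\langle\EE\kappa(x)\rangle\le\kappa_1$ for all $\gamma>0$, all $M\le RN$ and all sufficiently small $\eps$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples with $N,\Theta\to\infty$, along which $\eps$ may be taken as small as we wish. All limits below are along this sequence, and constants may depend on $r$ and $R$.

Step 1: the energy does not concentrate. We show that
\begin{equation}\label{UI}
\lim_{\delta\to0}\limsup\Big\langle\EE\frac1{N^2}\sum_{i<j}\frac{\one_{|x_i-x_j|\le\delta}}{|x_i-x_j|}\Big\rangle=0 .
\end{equation}
By \eqref{main}, $\langle\cD+\cX_a\rangle\le CN$. Proposition \ref{propstat} then gives $\langle\cJ\rangle\ge-CN$. So \eqref{avg} yields $\limsup\langle\cX_{a_K}\rangle/N\le C/K$ for every $K>0$, with $C$ independent of $K$.

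Let $\Lambda\ge4$ and $L=2a_K\sqrt{2\Lambda}$. Take $\delta\le r$ so small that $w_r(X)\ge1/(2|X|)$ for $|X|\le\delta$. Split $\EE\sum^*|X|^{-1}\one_{|X|\le\delta}$ into three parts.
\begin{enumerate}
\item The terms with $X\cdot z>\Lambda|X|^2$ give at most $C\cD/\Lambda$.
\item The other terms with $L|X|<|z|$ give at most $C\sqrt\Lambda\,\cX_{a_K}+o(N)$, by \eqref{collapse}.
\item The remaining terms give at most $L\,\EE\sum^*|z|^{-1}\one_{|z|\le L\delta}\le CL^3\delta^2N$, since $\nu\le C_r$.
\end{enumerate}
The $\limsup$ in \eqref{UI} is thus at most $C(\Lambda^{-1}+\sqrt\Lambda/K+L^3\delta^2)$. Let $\delta\to0$, then $K\to\infty$, then $\Lambda\to\infty$.

Step 2: momentum balance. For a smooth vector field $\Phi$ on $\TT$ put $p_\Phi=\frac1N\sum_iv_i\cdot\Phi(x_i)$. Let $F(\varrho)$ be a smooth function of finitely many integrals $\int g_k\,\dd\varrho$, with $g_k$ smooth. Put $A(t)=\EE[F(\pi_x)p_\Phi]$. Then
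\[
A'+\gamma A=\EE\Big[\frac{F}N\sum_i\big(v_i\cdot\nabla\Phi(x_i)v_i-\nabla_iV_\eps\cdot\Phi(x_i)\big)\Big]+\sum_k\EE\big[\partial_kF\;p_{\nabla g_k}\,p_\Phi\big].
\]
By \eqref{CR}, $A^2\le C\min(I,2M)/N$. As in the proof of \eqref{avg}, the average of the left side is $O(\Theta^{-1/2})$.

The conditional relative entropy of $v$ given $x$, with respect to $\mathfrak g$, has mean at most $I/2$. So \eqref{DV} and Gaussian integration give, for all small $s>0$,
\[
\EE p_\Phi^2\le C\,\frac{I+1}N,\qquad\EE\Big|\frac1N\sum_iv_i\cdot\nabla\Phi(x_i)v_i-\int\dv\Phi\,\dd\pi_x\Big|\le\frac{I+1}{sN}+Cs .
\]
Since $\langle I\rangle/N\le R/\Theta\to0$, we conclude that
\[
\Big\langle\EE\,F(\pi_x)\Big(\int\dv\Phi\,\dd\pi_x-\frac1{N^2}\sum_{i<j}\nabla W_\eps(x_i-x_j)\cdot(\Phi(x_i)-\Phi(x_j))\Big)\Big\rangle\to0 .
\]

Step 3: the limit. Along a subsequence, the time averaged law of $\pi_x$ converges weakly to a probability measure $Q$ on the compact space of probability measures on $\TT$. By \eqref{UI}, the Coulomb energy of $\varrho$ has finite $Q$-expectation.

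Each summand in the last display is at most $C_\Phi/|x_i-x_j|$. So \eqref{UI} allows us to pass to the limit, after splitting the potential at a small scale. We get $\int FD_\Phi\,\dd Q=0$ for all $F$. Hence $D_\Phi(\varrho)=0$ for $Q$-almost every $\varrho$. This holds simultaneously for a countable $C^1$-dense family of $\Phi$, and thus for all $\Phi$.

By Lemma \ref{lemrigid}, $Q$ is the Dirac mass at Lebesgue measure. The map $\varrho\mapsto\|\nabla^2W_r*\varrho\|_\infty$ is weakly continuous and vanishes there. Thus $\langle\EE\kappa\rangle\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $c_*=c_{r,\theta}/2$, with $c_{r,\theta}$ from \eqref{LD}, and let $R=\theta^{-1}\sup_\varrho\|\nabla^2W_r*\varrho\|_\infty$. We distinguish three cases.

If $M\le c_*N$, then $\rho_t(\kappa>\theta)\le C_{r,\theta}e^{-c_*N}$ by \eqref{LD}. So $\EE[\kappa|u|^2]\le C\theta(M+1)$ for large $N$, by \eqref{apriori}.

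If $M\ge RN$, then $\kappa|u|^2\le\theta RN\le\theta M$.

If $c_*N\le M\le RN$, Lemma \ref{lemmacro} with $\kappa_1=\theta c_*$ gives $\langle\EE[\kappa|u|^2]\rangle\le\theta M$.

In all cases, \eqref{main} and \eqref{diss} give, for large $\Theta$ and $N$,
\[
H(P_{t_*}|\mu_\eps)\le\big\langle H(\rho_t|m_\eps)+I/2\big\rangle\le C\theta(M+1).
\]
Here $C$ depends only on $\beta$.

Now let $P_0=h\mu$ with $h\le e^M$ symmetric. Approximate $h$ in $L^1(\mu)$ by regular symmetric functions $h_k\le e^M$. Start the regularized dynamics from $h_k\mu_\eps$, normalized to have mass one. Its density is at most $e^{M+1}$ for $k$ large and $\eps$ small.

The forces $\nabla V_\eps$ and $\nabla V$ agree as long as all distances exceed $\eps$, and the true dynamics has no collision. So the laws at time $t_*$ converge to $P_{t_*}$ as $\eps\to0$ and then $k\to\infty$. The same argument shows that $\mu$ is invariant. By lower semicontinuity, $H(P_{t_*}|\mu)\le C\theta(M+2)$. The entropy is nonincreasing in time and $\theta$ is arbitrary, so the theorem follows.
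\end{proof}

\section{Proof of Theorem \ref{thm2}}

This part is abstract. It plays the role that Rothaus' lemma plays for logarithmic Sobolev inequalities. Let $\theta<1/10$ be an absolute constant to be chosen, and take $\Theta,N_0$ from Theorem \ref{thm1}. Let $\cP$ be the operator $h_0\mapsto h_{\Theta\tau_\gamma}$. It preserves positivity, constants, the integral with respect to $\mu$, and symmetry. In this section all sets and functions are symmetric, integrals are taken against $\mu$, and constants are absolute.

For a set $A$ with $p=\mu(A)>0$, put $\ell=\log(1/p)$ and $g=\cP\one_A/p$. Then $g\le e^\ell$, and Theorem \ref{thm1} says that
\begin{equation}\label{sets}
\int g\log g\le\theta(\ell+1).
\end{equation}

\begin{lem}\label{lemgap}
There is an absolute $c_0>0$ such that $\|\cP f\|_2^2\le(1-c_0)\|f\|_2^2$ whenever $\int f=0$.
\end{lem}

\begin{proof}
Let $p\le1/2$, $k=\cP\one_A$, $B=\{k\ge3/4\}$ and $\alpha=\int_Bg$. Then $\mu(B)\le4p/3$. Suppose $\alpha\ge0.95$. Applying the data processing inequality to the partition $\{B,B^c\}$, and using $\ell\ge\log2$, we get
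\[
\int g\log g\ge0.95\,\big(\ell-\log\tfrac43\big)-0.2\ge\frac{\ell+1}{10}.
\]
This contradicts \eqref{sets}. Hence $\alpha<0.95$, and
\[
\int\one_{A^c}\,\cP^*\cP\one_A=\int k(1-k)\ge\frac14\int_{B^c}k\ge\frac p{80}.
\]
So the reversible Markov operator $\cP^*\cP$, acting on symmetric functions, has conductance at least $1/80$. Cheeger's inequality \cite{LS} bounds its spectral gap from below by $\frac18\,80^{-2}$.
\end{proof}

Put $\Psi(s)=s\log(1+s)$. This function is convex and increasing, and $\Psi(2s)\le4\Psi(s)$.

\begin{lem}\label{lemspike}
If $t\ge2$ and $tp\le1$, then $\int\Psi(t\cP\one_A)\le tp\,(\theta\log t+3)$.
\end{lem}

\begin{proof}
We have $\log g\le\ell$ and $\log t\le\ell$. By convexity of the positive part,
\[
\log(1+tpg)\le1+(\log g-\ell+\log t)_+\le1+\frac{\log t}\ell\log_+g .
\]
Multiply by $tpg$ and integrate. Then use $\int g\log_+g\le\theta(\ell+1)+1$.
\end{proof}

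\begin{proof}[Proof of Theorem \ref{thm2}]
Let $h$ be a symmetric probability density with $H=\int\Xi(h)<\infty$, where $\Xi(s)=s\log s-s+1$. For an integer $J\ge3$ write
\[
h-1=f+b,\qquad f=(h-1)\one_{h\le2^J},\qquad b=(h-1)\one_{h>2^J}.
\]
Let $A_j=\{2^j<h\le2^{j+1}\}$ and $\alpha_j=2^j\mu(A_j)\le1$. Then
\[
\int f^2\le C_JH,\qquad\sum_{j\ge J}j\alpha_j\le CH,\qquad\Big|\int f\Big|=\int b\le\min\Big(1,\frac{CH}J\Big).
\]

We have $\Xi(1+s)\le s^2$ for $s\ge-1$ and $\Xi(1+s)\le\Psi(s)$ for $s\ge0$. It follows that $\Xi(1+s+s')\le4s^2+4\Psi(s')$ for $s\ge-1$ and $s'\ge0$. By Lemma \ref{lemgap} and Jensen's inequality, for $n\ge1$,
\[
\int\Xi(\cP^nh)\le4(1-c_0)^nC_JH+\frac{CH}J+4\int\Psi(\cP b).
\]

Next, $\cP b\le2\sum_{j\ge J}k_j$ with $k_j=2^j\cP\one_{A_j}$. Convexity, with the weights $j^{-2}$, gives
\[
\Psi\Big(\sum_jk_j\Big)\le\sum_jk_j\log(1+j^2k_j)\le\sum_j\big(\Psi(k_j)+2k_j\log j\big).
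\]
By Lemma \ref{lemspike},
\[
\int\Psi(\cP b)\le4\sum_{j\ge J}\alpha_j(\theta j+3+2\log j)\le C\Big(\theta+\frac{\log J}J\Big)H .
\]
Choose $\theta$ small, then $J$ large, then $n$ large. All three are absolute constants, and $\int\Xi(\cP^nh)\le H/2$. Iteration and monotonicity of the entropy give the first claim, with $c=\log2/(n\Theta)$. The $L^2$ estimate follows in the same way from Lemma \ref{lemgap}, after decreasing $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{DV} and Lemma \ref{lemZ},
\[
H(P_t|\cM^{\otimes N})=H(P_t|\mu)+\int\log m\,\dd P_t\le2H(P_t|\mu)+C .
\]
For an exchangeable law, $k^{-1}H(P_t^k|\cM^{\otimes k})$ is nondecreasing in $k$. Apply Theorem \ref{thm2}.
\end{proof}

\section{On the rate of convergence}

For $\gamma\le1$ the order of the rate cannot be improved. The internal forces sum to zero, so $N^{-1/2}\sum_iv^i_t$ is an Ornstein-Uhlenbeck process with rate $\gamma$. Let $P_0$ be obtained from $\mu$ by adding the same vector to all velocities. Then $H(P_t|\mu)\ge e^{-2\gamma t}H(P_0|\mu)$. If this vector does not depend on $N$, then $H(P_0|\mu)$ is of order $N$, and convergence in total variation takes a time of order at least $\gamma^{-1}\log N$. This matches the upper bound given by Theorem \ref{thm2}.

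The result has three limitations. First, $c$ and $N_0$ are not explicit. This comes only from the compactness argument of Lemma \ref{lemmacro}, which is needed when the entropy is of order $N$. Second, exchangeability is used in an essential way in Lemma \ref{lempairs}, and we make no claim for general initial laws. Third, we have treated only the torus with a uniform background, and the Coulomb singularity is the strongest that our argument allows. Indeed, a pair compressed as in \eqref{collapse} has an energy of order $s^{-1/2}$, where $s$ is a small eigenvalue of $\nabla S$. This is exactly the power that Proposition \ref{propdyn} extracts from the velocity Fisher information.

\end{document}
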